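\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hr}{\hat\rho}
\newcommand{\hj}{\hat\jmath}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Stable strong collapse without symmetry for\\ mass-supercritical Hartree equations}
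\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A wave collapse is called strong if it drives a positive amount of mass into the singularity. For mass-supercritical Schr\"odinger equations, the known stable singularities either absorb no mass or require symmetry. We consider the focusing Hartree equation with kernel $|x|^{-a}$, $a>2$, and a defocusing power of the same scaling. We prove two results. First, an explicit open subset of $H^1(\R^d)$, $d\ge3$, leads to strong collapse at a point, on the length scale $(T-t)^{2/(a+2)}$. This set reaches down to the sharp mass threshold for blow-up. Second, for the Newtonian kernel in dimension five, the collapsing core converges to a homologous star determined by the absorbed mass, and this mass takes a continuum of values.

The proofs rest on a monotonicity formula which holds at the level of finite energy. They also describe the collapse of weak solutions to the mass-critical Euler-Poisson system in dimensions $d\ge5$, with shocks and vorticity allowed.
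\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Hartree equation with local repulsion}

We study a wave field $u:[0,T)\times\R^d\to\mathbb C$ subject to long-range attraction and local repulsion,
\begin{equation}\label{E:NLS}
i\partial_tu+\tfrac12\Delta u=|u|^{2\theta}u-(W*|u|^2)u,\qquad W(x)=|x|^{-a},\qquad\theta=\frac ad .
\end{equation}
Throughout the paper $d\ge3$ and $2<a<d$, so that both nonlinear terms are mass-supercritical. Whenever we speak of \eqref{E:NLS} we also assume that they are energy-subcritical,
\begin{equation}\label{E:SUB}
a<\min\Big\{4,\frac{2d}{d-2}\Big\}.
\end{equation}
This allows every $a\in(2,3)$ in dimension three. It also allows the Newtonian kernel $a=3$ in dimension five.

Let $\gamma=1+\theta$. To a density $\rho\ge0$ we associate the pressure, the internal energy and the attraction energy
\[
p(\rho)=\frac\theta\gamma\rho^\gamma,\qquad U[\rho]=\frac1\gamma\int\rho^\gamma,\qquad G[\rho]=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|^a}\,dx\,dy .
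\]
The fields $\rho=|u|^2$, $j=\operatorname{Im}(\bar u\nabla u)$ and $\Pi=\operatorname{Re}(\nabla\bar u\otimes\nabla u)$ satisfy, with $\hbar=1$,
\begin{align}
\partial_t\rho+\dv j&=0,\label{E:CONT}\\
\partial_tj+\dv\Pi+\nabla p(\rho)&=\rho\nabla W*\rho+\frac{\hbar^2}4\nabla\Delta\rho .\label{E:MOM}
\end{align}
The conserved mass and energy are
\[
M=\int\rho,\qquad E=K+U-G,\qquad\text{where }K=\frac12\int\tr\Pi .
\]
If instead $\hbar=0$, $j=\rho v$ and $\Pi=\rho v\otimes v$, then \eqref{E:CONT}--\eqref{E:MOM} is the Euler-Riesz system for a polytropic gas. For $a=d-2$ it is the mass-critical Euler-Poisson system, and $a>2$ means $d\ge5$. We treat the two values of $\hbar$ together.

\subsection{The critical mass and homologous collapse}

The energies $U$ and $G$ scale in the same way under mass-preserving dilations. Their competition is therefore decided by the mass. We define $M_c\in(0,\infty)$ as the optimal constant in
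\begin{equation}\label{E:HLS}
G[\rho]\le\Big(\frac{\|\rho\|_{L^1}}{M_c}\Big)^{1-\theta}U[\rho],
\end{equation}
which follows from the Hardy-Littlewood-Sobolev and H\"older inequalities. If $M\le M_c$ then $K\le E$, and the solution of \eqref{E:NLS} is global. Set
\begin{equation}\label{E:BETA}
\beta=\frac2{a+2},\qquad\kappa=1-2\beta>0,\qquad\delta=\beta(1-\beta)=\frac a2\beta^2 .
\end{equation}
When $\hbar=0$, the pair
\[
\rho=(T-t)^{-\beta d}\mu\Big(\frac x{(T-t)^\beta}\Big),\qquad v=-\frac{\beta x}{T-t}
\]
solves \eqref{E:CONT}--\eqref{E:MOM} precisely when
\begin{equation}\label{E:PROFILE}
\nabla p(\mu)=\mu\nabla\Big(W*\mu+\frac\delta2|y|^2\Big).
\end{equation}
In such a homologous collapse the whole mass reaches the origin at time $T$. For Newtonian gravity these motions were found by Goldreich and Weber \cite{GW}; see \cite{Makino}, and \cite{DXY} for higher dimensions.

\subsection{Main results and review}

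Zakharov and Kuznetsov \cite{ZK} distinguished strong collapse, which traps a finite mass, from weak collapse, which does not. For the cubic equation in three dimensions they derived a formal strong collapse and found it unstable to short waves. In the resulting picture, stable collapse is strong in the mass-critical case and weak in the supercritical case, see \cite{Sulem}. We ask whether a mass-supercritical Schr\"odinger equation can have a strong collapse that survives \emph{every} small perturbation in the energy space. The answer is yes.

\begin{theorem}[Informal statement]\label{T:1}
For every $M$ slightly larger than $M_c$ there are data of mass $M$ with a neighbourhood in $H^1(\R^d)$ on which all solutions of \eqref{E:NLS} blow up in finite time. They satisfy $\|\nabla u(t)\|_{L^2}\approx(T-t)^{-a/(a+2)}$ and form a Dirac mass of size $m>M_c$.
\end{theorem}

\begin{theorem}[Informal statement]\label{T:2}
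For the Newtonian kernel, the rescaled density of these solutions converges to the unique solution of \eqref{E:PROFILE} with mass $m$. The absorbed mass $m$ depends continuously on the data and fills an interval.
\end{theorem}

Theorem~\ref{T:1} is made precise in Theorem~\ref{T:MAIN} and Corollary~\ref{C:MAIN}, and Theorem~\ref{T:2} in Theorem~\ref{T:PROFILE} and Corollary~\ref{C:PROFILE}.

In the mass-critical case, the log-log collapse of Merle and Rapha\"el is stable in $H^1$ and absorbs exactly the ground state mass \cite{MR,Ra2005}. In the supercritical case, stability without symmetry is known for collapse at the parabolic scale $\sqrt{T-t}$. We mention the slightly supercritical theorem of Merle, Rapha\"el and Szeftel \cite{MRS2010} and the recent defocusing example \cite{OpenAI}; for numerical work on Hartree equations see \cite{YRZ}. These singularities are weak. Supercritical strong collapse is known in symmetry classes. Standing rings concentrate mass on a sphere and are stable under radial perturbations \cite{Ra2006,RS}. Collapsing rings are special radial solutions which concentrate mass at a point \cite{MRS2014,HPR}. To our knowledge, Theorem~\ref{T:1} gives the first supercritical strong collapse that is stable with no symmetry imposed.

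Along the way we show that negative energy forces blow-up near the mass $M_c$. The classical arguments need finite variance \cite{Glassey} or radial symmetry \cite{OT}. For the cubic equation both assumptions were recently removed by Yang \cite{Yang}, using a virial multiplier adapted to the mass distribution. Our multiplier also depends on the solution. It is built differently, and it detects the rate and the absorbed mass.

For self-gravitating gases in three dimensions, the Larson-Penston collapse is radially stable \cite{GHJS}. The stability theory of homologous stars concerns the expanding ones, in the work of Had\v zi\'c and Jang \cite{HJ} and of Had\v zi\'c, Jang and Lam \cite{HJL}. These papers exploit a friction term produced by self-similar coordinates, which has the wrong sign for a three-dimensional collapse. We use the same term. Its coefficient is the number $\kappa$ in \eqref{E:BETA}, and it favours collapse exactly when $a>2$.

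Our results have three limits. The local repulsion is essential, and we make no claim about a single focusing power. We identify the profile only for the Newtonian kernel. Finally, for $\hbar=0$ we describe every weak solution that exists up to its collapse, but we do not construct weak solutions. The results for \eqref{E:NLS} are unconditional.

The paper is organised as follows. Section~\ref{S:PRE} introduces the class of solutions and the variational bounds. In Section~\ref{S:STABLE} we derive the monotonicity formula and prove Theorem~\ref{T:1}. Section~\ref{S:NEWTON} contains the proof of Theorem~\ref{T:2}. A compactness lemma is proved in Appendix~\ref{S:APP}.

\section{Notation and preliminary lemmas}\label{S:PRE}

We write $B_R(z)$ for a ball, $B_R=B_R(0)$, $\langle r\rangle=(1+r^2)^{1/2}$, and
\[
\M_R[\rho]=\sup_z\int_{B_R(z)}\rho .
\]
We fix a smooth radial cutoff $0\le\chi\le1$ which equals $1$ on $B_1$ and $0$ outside $B_2$. We always assume $M<M_c+\eta$, where $\eta\in(0,M_c/10)$ depends only on $d$ and $a$ and will be decreased finitely many times. The relation $a\beta=2-2\beta=1+\kappa$ is used repeatedly.

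\subsection{Admissible flows}

The force $\rho\nabla W*\rho$ acts on a Lipschitz vector field $X$ as $-\B_\rho[X]$, where
\[
\B_\rho[X]=\frac a2\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^{a+2}}\rho(x)\rho(y)\,dx\,dy .
\]
Note that $\B_\rho[x]=aG$ and $d\int p(\rho)=aU$.

\begin{definition}[Admissible flows]\label{D:FLOW}
Let $\hbar\in\{0,1\}$. An admissible flow on $[0,T)$ is a distributional solution $(\rho,j,\Pi)$ of \eqref{E:CONT}--\eqref{E:MOM}, integrable in $x$ for each $t$, with the following properties.
\begin{enumerate}[(i)]
\item $\rho$ and $j$ are continuous in time as distributions, and $U$ is locally bounded on $[0,T)$.
\item $\rho\ge0$, the matrix $\Pi$ is symmetric and nonnegative, and for each $t$
\begin{equation}\label{E:PSD}
\rho\,\Pi\ge j\otimes j+\frac{\hbar^2}4\nabla\rho\otimes\nabla\rho .
\end{equation}
\item For each $t$ we have $\int\rho=M$ and $K+U-G\le E$, where $M$ and $E$ are the initial mass and energy.
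\item If $a=d-2$, then $\rho\in L^{2-1/d}([0,T']\times\R^d)$ for all $T'<T$.
\end{enumerate}
The flow \emph{blows up} if $T<\infty$ and $U$ is unbounded on $[0,T)$.
\end{definition}

Property (iv) makes the Newtonian force integrable and is needed only in Section~\ref{S:NEWTON}. By a cutoff argument, test functions that are bounded together with their derivatives are allowed.

We use the standard Cauchy theory for \eqref{E:NLS} under \eqref{E:SUB}, see \cite[Chapter 4]{Caz}. Each $u_0\in H^1$ has a unique maximal solution $u\in C([0,T);H^1)$. It conserves mass and energy and satisfies \eqref{E:CONT}--\eqref{E:MOM}. On compact subintervals it depends continuously on $u_0$, and $u$ and $\nabla u$ lie in all Strichartz spaces. The time $T$ is lower semicontinuous in $u_0$, and $K\to\infty$ if $T<\infty$.

These solutions are admissible flows. Indeed \eqref{E:PSD} holds with equality. For $(d,a)=(5,3)$, property (iv) follows from $u\in L^{18/5}_tW^{1,18/7}_x\subset L^{18/5}_{t,x}$. By \eqref{E:HLS}, a maximal solution with $T<\infty$ blows up in the sense of Definition~\ref{D:FLOW}.

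\subsection{Basic bounds on the attraction term}

The short-range part of the attraction only feels the local mass. For $0<\nu<d$ let $C_\nu$ be the best constant in $\iint\rho\rho|x-y|^{-\nu}\le C_\nu\|\rho\|_{L^1}^{1-\nu/d}\int\rho^{1+\nu/d}$.

\begin{lemma}[Localisation]\label{L:LOC}
For $R>0$ and $0<\sigma<1/d$,
\begin{equation}\label{E:LOC}
(1-d\sigma)\iint_{|x-y|\le\sigma R}\frac{\rho(x)\rho(y)}{|x-y|^\nu}\le C_\nu\M_R[\rho]^{1-\nu/d}\int\rho^{1+\nu/d}.
\end{equation}
In particular, if $\rho$ has mass $M$,
\begin{equation}\label{E:LOCG}
(1-d\sigma)G\le(\M_R/M_c)^{1-\theta}U+M^2(\sigma R)^{-a}.
\end{equation}
\end{lemma}

\begin{proof}
Apply the global inequality to $\rho\mathbf 1_{B_R(z)}$ and integrate in $z$. If $|x-y|\le\sigma R$, the set of $z$ with $x,y\in B_R(z)$ has measure at least $(1-\sigma)^d|B_R|\ge(1-d\sigma)|B_R|$.
\end{proof}

For an admissible flow and $\eps\in(0,M_c/4)$, the bounds \eqref{E:HLS} and \eqref{E:LOCG} give
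\begin{align}
K&\le E+C\eta U,\label{E:KU}\\
K+c_\eps U&\le E+C_\eps R^{-a}\qquad\text{whenever }\M_R\le M_c-\eps .\label{E:SPREAD}
\end{align}
The first of these says that the motion is slow. A flow that blows up must therefore be concentrated well in advance.

\begin{lemma}[Early concentration]\label{L:EARLY}
Let $\eta$ be small in terms of $\eps$, and let the flow blow up at $T$. If $E_+(T-t)^{a\beta}\le\eta$, then
\[
\M_{2(T-t)^\beta}[\rho(t)]\ge M_c-2\eps .
\]
\end{lemma}

\begin{proof}
Put $R=(T-t)^\beta$ and $N(t')=\sup_z\int\chi((x-z)/R)\rho(t')$, so that $\M_R\le N\le\M_{2R}$. By \eqref{E:CONT}, $N$ is locally Lipschitz and $|N'|\lesssim R^{-1}\sqrt K$. While $N\le M_c-\eps$, the bounds \eqref{E:SPREAD} and \eqref{E:KU} give $U\lesssim_\eps R^{-a}$ and $K\lesssim_\eps\eta R^{-a}$. As $U$ is unbounded, there is a first time in $[t,T)$ at which $N\ge M_c-\eps$. Hence
\[
N(t)\ge M_c-\eps-C_\eps\sqrt\eta\,(T-t)R^{-1-a/2}=M_c-\eps-C_\eps\sqrt\eta .\qedhere
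\]
\end{proof}

\section{Nonradial stability of strong collapse}\label{S:STABLE}

\subsection{Formulation and statement of the result}

\subsubsection{The equations in self-similar coordinates}

Fix a finite time $T'\le T$ and a centre $z\in\R^d$. We let
\[
\tau=T'-t,\qquad s=-\log\tau,\qquad y=\frac{x-z}{\tau^\beta},
\]
and $(\hr,\hj,\hat\Pi)=\tau^{\beta d}(\rho,\tau^{1-\beta}j,\tau^{2-2\beta}\Pi)$. The momentum and stress relative to the homologous motion are
\[
J=\hj+\beta y\hr,\qquad\Sigma=\hat\Pi+\beta(y\otimes\hj+\hj\otimes y)+\beta^2\hr\,y\otimes y .
\]
The chain rule turns \eqref{E:CONT}--\eqref{E:MOM} into
\begin{align}
\partial_s\hr+\dv J&=0,\label{E:SSCONT}\\
\partial_sJ+\kappa J+\dv\Sigma+\nabla p(\hr)&=\hr\nabla W*\hr+\delta y\hr+\frac{\hbar^2\tau^{2\kappa}}4\nabla\Delta\hr .\label{E:SSMOM}
\end{align}
Inequality \eqref{E:PSD} becomes
\begin{equation}\label{E:SSPSD}
\hr\,\Sigma\ge J\otimes J+\frac{\hbar^2\tau^{2\kappa}}4\nabla\hr\otimes\nabla\hr .
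\end{equation}
The energies of the rescaled fields are $(\hat K,\hat U,\hat G)=\tau^{a\beta}(K,U,G)$, and so
\begin{equation}\label{E:SSENERGY}
\hat K+\hat U-\hat G\le E\tau^{a\beta}.
\end{equation}

\subsubsection{The main theorem}

We say that a flow blows up \emph{at the homologous rate} if it blows up and
\begin{equation}\label{E:RATE}
\limsup_{t\to T}\,(T-t)^{a\beta}U(t)<\infty .
\end{equation}

\begin{theorem}[Strong collapse]\label{T:MAIN}
Let $d\ge3$ and $2<a<d$. There are $\eta,C_0,C_*>0$, depending only on $d$ and $a$, such that every admissible flow on $[0,T)$ with $M<M_c+\eta$ has the following properties.
\begin{enumerate}[(i)]
\item If $E<0$, then $T^\beta\le C_0(|E|^{-1/a}+\hbar|E|^{-1/2})$.
\item Suppose that the flow blows up. Then $\rho(t)$ converges weakly to a measure $\rho_T$ which has an atom of mass $m\ge M_c$ at a point $x_*$. For all large $R$,
\begin{equation}\label{E:CORE}
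\lim_{t\to T}\int_{|x-x_*|<R(T-t)^\beta}\rho(t,x)\,dx=m .
\end{equation}
If \eqref{E:RATE} holds, then $m>M_c$, and near $T$ both $(T-t)^{a\beta}K$ and $(T-t)^{a\beta}U$ lie between two positive constants.
\item Suppose that the flow blows up, that $E<0$, and that
\begin{equation}\label{E:CRIT}
\inf_{z\in\R^d}\int\min\big\{|E|^{2/a}|x-z|^2,1\big\}\rho(0,x)\,dx>C_*\Big(M-M_c+\hbar^2|E|^{-\frac{a-2}a}\Big).
\end{equation}
Then \eqref{E:RATE} holds.
\end{enumerate}
\end{theorem}

By \eqref{E:CORE} and H\"older's inequality, $U\gtrsim(T-t)^{-a\beta}$ near $T$ for every blow-up. Thus \eqref{E:RATE} is the slowest possible rate.

\begin{corollary}\label{C:MAIN}
Assume \eqref{E:SUB}, and let $\mathcal O$ be the set of $u_0\in H^1(\R^d)$ satisfying $M<M_c+\eta$, $E<0$ and \eqref{E:CRIT}. Then $\mathcal O$ is open and contains $C_c^\infty$ data of every mass in $(M_c,M_c+\eta)$. Every solution of \eqref{E:NLS} starting in $\mathcal O$ blows up at a finite time $T$, and as $t\to T$
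\[
\|\nabla u(t)\|_{L^2}\approx(T-t)^{-\frac a{a+2}},\qquad|u(t)|^2\rightharpoonup\rho_T\ge m\delta_{x_*},\qquad m>M_c .
\]
\end{corollary}

\begin{remark}
The threshold $M_c$ is sharp, since solutions with $M\le M_c$ are global. The exponent $a/(a+2)$ exceeds $1/2$, and the core is much wider than $\sqrt{T-t}$.
\end{remark}

\subsubsection{Proof strategy}

The friction $\kappa J$ in \eqref{E:SSMOM} suggests a Lyapunov functional in the spirit of Giga and Kohn \cite{GK}. The natural candidate involves $\int|y|^2\hr$. It diverges as soon as any mass is left behind, and for \eqref{E:NLS} such leakage cannot be ruled out. We work instead with a weighted mass $\Theta$, whose weight is an inverted parabola on the core and decays outside. As in Huisken's formula \cite{Huisken}, its limit $\Theta_\infty$ carries information about the singularity. A point mass $M_c$ gives a definite value of $\Theta$. Once $\Theta$ is below that value, the core can never become much smaller than $\tau^\beta$.

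The difficulty is the attraction across the sphere where the weight stops being quadratic. A fixed cutoff leaves an error that need not be integrable in $s$. We therefore let the solution choose the centre and the radius of this sphere, by maximising over both with a penalty. Maximality forces the mass near the sphere to be so small that the error is absorbed (Lemma~\ref{L:EXT}). The motion of the maximiser costs nothing, because a supremum inherits lower bounds on second derivatives.

\subsection{The weights and the exterior estimate}

For $h\in[0,\frac12]$ and $r\ge0$ let $\ell(r)=(r-1+h)_+$ and
\[
\psi_h(r)=\int_r^\infty t\big(1+(t-1)_+^{d+2}\big)^{-\frac4{d+2}}dt+\eps_0\,\chi(r/2)\,\ell(r)^{d+3}.
\]
We regard $\psi_h$ as a radial function on $\R^d$ and define
\[
k=-\psi_h'/r,\qquad\omega=1-k,\qquad X_h(x)=x+\nabla\psi_h(x)=\omega(|x|)x .
\]
The number $\psi_*=\psi_h(0)$ does not depend on $h$. We fix $\eps_0>0$ so small that, uniformly in $h$,
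\begin{equation}\label{E:WEIGHTS}
k'\le0,\qquad k\approx\langle r\rangle^{-4},\qquad\omega\approx\min\{\ell,1\}^{d+2},\qquad\dv X_h\approx\min\{\ell,1\}^{d+1}.
\end{equation}
To see that this is possible, note that for $r\le2$ the second term of $\psi_h$ adds $\eps_0(d+3)\ell^{d+2}/r$ to $\omega$, and the derivative of this function is comparable to $\eps_0\ell^{d+1}$. On $[2,4]$ the first term alone has $k'<0$ and $0<k<1$, and the second is a small perturbation. For $r\ge4$ the second term vanishes.

We also have $|\nabla^i\psi_h|\lesssim\langle r\rangle^{-2-i}$ for $i\le5$, and
\begin{equation}\label{E:PARABOLA}
\psi_h=\psi_*-\frac{r^2}2\quad\text{for }r\le\frac12,\qquad\quad0<\psi_h\le\psi_*-\frac18\quad\text{for }r\ge\frac12 .
\end{equation}

\begin{lemma}[Exterior estimate]\label{L:EXT}
There are $\eps_1\in(0,M_c/4)$ and $C>0$ with the following property. Let $0\le\rho\in L^\gamma$ have mass at most $2M_c$, of which at most $\eps_1$ lies outside $B_{1/2}$. Suppose that $h$ maximises $\int\psi_h\rho-h^{2d+7}$ over $[0,\frac12]$. Then
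\begin{equation}\label{E:EXT}
\B_\rho[X_h]\le\int p(\rho)\dv X_h+C\int k\omega|x|^2\rho .
\end{equation}
\end{lemma}

\begin{proof}
We first draw two consequences of maximality. Comparison with the parameter $0$ gives
\begin{equation}\label{E:MAX1}
h^{2d+7}\le\int(\psi_h-\psi_0)\rho\lesssim\int k\omega|x|^2\rho .
\end{equation}
For $t>0$ let $S_t=\{1-h-t\le|x|\le2\}$. If $h\le t\le\frac18$, then $\psi_{h+2t}-\psi_h$ is nonnegative, and it is at least $\eps_0t^{d+3}$ on $S_t$. Comparison with the parameter $h+2t$ gives $\eps_0t^{d+3}\int_{S_t}\rho\le(3t)^{2d+7}$. Hence
\begin{equation}\label{E:MAX2}
\int_{S_t}\rho+\int_{B_t(x)}\rho\lesssim t^{d+4}\qquad\text{for all }t\ge h\text{ and all }x\text{ with }0<\ell(|x|)<\tfrac18 .
\end{equation}
Here we used that $B_t(x)\subset S_t$ for $t\le\frac18$, and that the bound is trivial for $t\ge\frac18$.

Write $X=X_h$, $g=\dv X$ and $\ell=\ell(|x|)$. By symmetry it suffices to integrate
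\[
\Gamma(x,y)=\frac{|X(x)-X(y)|}{|x-y|^{a+1}}
\]
against $\rho(x)\rho(y)$ over $|y|\le|x|$. We may assume $\ell>0$, since otherwise $\Gamma=0$. There are three cases.

\emph{Case 1: $|x-y|\le\ell/2$.} We have $0\le\nabla X\le g\,\Id$, and $g$ is comparable to $g(x)$ on the segment $[x,y]$. Thus $\Gamma\lesssim\sqrt{g(x)g(y)}\,|x-y|^{-a}$. By the Hardy-Littlewood-Sobolev and H\"older inequalities the contribution is at most
\[
C\|\sqrt g\,\rho\|_{L^{2/(2-\theta)}}^2\le C\Big(\int_{g>0}\rho\Big)^{1-\theta}\int g\rho^\gamma\le C\eps_1^{1-\theta}\int g\rho^\gamma .
\]
For small $\eps_1$ this is covered by the pressure term in \eqref{E:EXT}.

\emph{Case 2: $|x-y|>\ell/2$ and $\ell\ge\frac18$.} Now $|x-y|\gtrsim|x|$. Since $X$ is Lipschitz and $a>2$, we get $\Gamma\lesssim|x|^{-a}\lesssim k\omega|x|^2$.

\emph{Case 3: $|x-y|>\ell/2$ and $\ell<\frac18$.} Since $|X(y)|\le|X(x)|$, we have $\Gamma\lesssim\omega(|x|)|x-y|^{-a-1}$. A dyadic sum using \eqref{E:MAX2} shows that
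\[
\int_{|x-y|>h}|x-y|^{-a-1}\rho(y)\,dy\lesssim1 .
\]
So the pairs with $|x-y|>h$ contribute at most $C\int k\omega|x|^2\rho$. For the remaining pairs, $\Gamma\lesssim\ell^{d+1-a}\lesssim1$, $x\in S_h$ and $|x-y|\le h$. By \eqref{E:MAX2} they contribute at most $Ch^{2d+8}$, which is controlled by \eqref{E:MAX1}.
\end{proof}

\subsection{The monotonicity formula}

For a large constant $A\ge4$, depending only on $d$ and $a$, we define
\begin{equation}\label{E:THETA}
\Theta[\rho;\tau]=\max_{z\in\R^d,\ 0\le h\le1/2}\Big\{\int\psi_h\Big(\frac{x-z}{A\tau^\beta}\Big)\rho(x)\,dx-h^{2d+7}\Big\}.
\end{equation}
The maximum exists because the weights decay at infinity. It is Lipschitz in $\rho\in L^1$ and, for bounded mass, in $\log\tau$. By \eqref{E:PARABOLA},
\begin{equation}\label{E:THETALOW}
\Theta[\rho;\tau]\ge\big(\psi_*-\tfrac12r^2\big)\M_{rA\tau^\beta}[\rho]\qquad\text{for }0<r\le\tfrac12 .
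\end{equation}

Along a flow we write $\Theta(s)=\Theta[\rho(t);T'-t]$ and choose a maximiser $(z(s),h(s))$ measurably. The \emph{dissipation} is
\[
\D(s)=\int k\tr\Sigma+\omega\tr\hat\Pi .
\]
Here the coordinates are centred at $z(s)$, and $k,\omega$ belong to $h(s)$ and are evaluated at $|y|/A$. Since $k+\omega=1$, any two vectors satisfy $k|w|^2+\omega|v|^2\ge k\omega|w-v|^2$. Also $\tr\hat\Pi\le2\tr\Sigma+2\beta^2|y|^2\hr$, and $k|y|^2$ is bounded. Therefore
\begin{equation}\label{E:DCONTROLS}
\beta^2\int k\omega|y|^2\hr\le\D,\qquad\qquad\hat K\le\D+C .
\end{equation}
We say that the flow is \emph{concentrated} at time $s$ if $\Theta(s)\ge\psi_*M-\eps_1/8$. In that case, by \eqref{E:PARABOLA}, at most mass $\eps_1$ lies outside $B_{A\tau^\beta/2}(z(s))$.

\begin{proposition}[Monotonicity formula]\label{P:MONO}
If $A$ is large enough, then on every interval on which the flow is concentrated,
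\begin{equation}\label{E:MONO}
A^2(\Theta''-\Theta')\ge\frac{a-2}4\D-aE\tau^{a\beta}-C\hbar^2\tau^{2\kappa}
\end{equation}
in the sense of distributions in $s$.
\end{proposition}

\begin{proof}
First freeze $(z,h)$ and let $\Theta_{z,h}(s)$ be the expression in braces in \eqref{E:THETA}. Put $\Psi(y)=A^2\psi_h(y/A)$, so that $\nabla\Psi=-ky$ and $\nabla^2\Psi\ge-k\,\Id$. By \eqref{E:SSCONT}--\eqref{E:SSMOM} we have $A^2\Theta_{z,h}'=\int\nabla\Psi\cdot J$ and
\begin{multline}\label{E:FROZEN}
A^2(\Theta_{z,h}''-\Theta_{z,h}')=\int\Big(\nabla^2\Psi:\Sigma+a\beta k\,y\cdot J-\frac a2\beta^2k|y|^2\hr\Big)\\
+\int p(\hr)\Delta\Psi-\B_{\hr}[\nabla\Psi]-\frac{\hbar^2\tau^{2\kappa}}4\int\hr\,\Delta^2\Psi .
\end{multline}
The definition of $\Sigma$ gives $2\beta y\cdot J-\beta^2|y|^2\hr=\tr\Sigma-\tr\hat\Pi$. We add $a(\hat K+\hat U-\hat G)$ to both sides of \eqref{E:FROZEN} and use \eqref{E:SSENERGY}. With $X=y+\nabla\Psi$ this yields
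\begin{multline}\label{E:FROZEN2}
A^2(\Theta_{z,h}''-\Theta_{z,h}')+aE\tau^{a\beta}+C\hbar^2\tau^{2\kappa}\\
\ge\int\Big(\frac{a-2}2k\tr\Sigma+\frac a2\omega\tr\hat\Pi\Big)+\int p(\hr)\dv X-\B_{\hr}[X].
\end{multline}
Suppose now that $(z,h)$ is the chosen maximiser at the time considered. Lemma~\ref{L:EXT} applies to $A^d\hr(A\,\cdot)$. After rescaling, it and \eqref{E:DCONTROLS} give
\[
\int p(\hr)\dv X-\B_{\hr}[X]\ge-CA^{-a-2}\int k\omega|y|^2\hr\ge-\frac{a-2}4\D
\]
for large $A$. So the right side of \eqref{E:FROZEN2} is at least $\frac{a-2}4\D$.

It remains to pass to the maximum. By \eqref{E:FROZEN}, on compact time intervals $\Theta_{z,h}''$ is uniformly bounded and uniformly Lipschitz in $(z,h)$. Thus $\Theta$ is locally semiconvex, and the singular part of the measure $\Theta''$ is nonnegative. By considering a countable dense set of parameters, we see that almost every $s$ is a Lebesgue point of all the functions $\Theta_{z,h}''$ at once. At almost every such $s$ the function $\Theta$ has a second order Taylor expansion. Since $\Theta-\Theta_{z(s),h(s)}$ is nonnegative and vanishes at $s$, its first derivative there is zero and its second derivative is nonnegative. This proves \eqref{E:MONO}.
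\end{proof}

For a suitable constant $C_1$, the corrected functional
\[
\tilde\Theta=\Theta+e(\tau),\qquad e(\tau)=C_1\big(E_+\tau^{a\beta}+\hbar^2\tau^{2\kappa}\big),
\]
therefore satisfies
\begin{equation}\label{E:MONO2}
\tilde\Theta''-\tilde\Theta'\ge c\D\ge0
\end{equation}
while the flow is concentrated. In particular $e^{-s}\tilde\Theta'$ is nondecreasing there.

We now fix the constants. If $\eta\le\eps$ and $\M_{2\tau^\beta}\ge M_c-2\eps$, then \eqref{E:THETALOW} gives $\Theta\ge(\psi_*-2A^{-2})(M-3\eps)$. We take $A$ large, then $\eps$ small, and then $\eta\le\eps$ so small that Lemma~\ref{L:EARLY} applies and
\begin{equation}\label{E:REGIME}
\text{the flow is concentrated whenever}\quad\M_{2\tau^\beta}\ge M_c-2\eps\quad\text{or}\quad\Theta\ge\psi_*M_c .
\end{equation}
None of the constants in \eqref{E:MONO}--\eqref{E:MONO2} depends on $\eta$.

\subsection{Asymptotic stationarity}

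In this subsection the flow blows up at $T$, and $T'=T$.

\begin{lemma}\label{L:LIMIT}
Let $s_0\ge-\log T$ satisfy $E_+e^{-a\beta s_0}\le\eta$. Then $\Theta$ has a limit $\Theta_\infty$, and
\begin{equation}\label{E:LIMIT}
\Theta_\infty\le\Theta(s)+e(\tau)\quad\text{for }s\ge s_0,\qquad\qquad\int_{s_0+1}^\infty\D\,ds<\infty .
\end{equation}
The densities $\rho(t)$ converge weakly to a measure $\rho_T$. For $s\ge\max\{s_0,0\}+1$ and bounded Lipschitz $f$,
\begin{equation}\label{E:W1}
\Big|\int f\rho(t)-\int f\,d\rho_T\Big|\le C\tau^\beta\|\nabla f\|_{L^\infty},
\end{equation}
with $C=C(d,a)$. There is a point $x_*$ such that $|z(s)-x_*|\le C\tau^\beta$ for these $s$, and $m:=\rho_T(\{x_*\})\ge M_c$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:EARLY} and \eqref{E:REGIME}, the flow is concentrated on $[s_0,\infty)$. If $\tilde\Theta'$ were positive somewhere, \eqref{E:MONO2} would make $\tilde\Theta$ grow exponentially. But $\tilde\Theta$ is bounded, so it is nonincreasing. Integrating \eqref{E:MONO2} gives \eqref{E:LIMIT}.

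Testing \eqref{E:MONO2} with translates of a fixed bump function gives $\int_s^{s+1}\D\le C(d,a)$ for $s\ge\max\{s_0,0\}+1$. By \eqref{E:DCONTROLS},
\[
\int_t^T\sqrt K\,dt'=\int_s^\infty e^{-\beta s'}\hat K^{1/2}\,ds'\lesssim\tau^\beta .
\]
Together with \eqref{E:CONT} this proves the convergence and \eqref{E:W1}.

Blow-up requires $M\ge M_c$, so the ball $B_{A\tau^\beta/2}(z(s))$ carries at least three quarters of the mass. Consider this ball and the corresponding ball at a later time, and let $L$ be the distance between them. Let $f$ be the distance to the first ball, truncated at $L$. Then $\int f\rho$ increases by at least $LM/2$ between the two times, and \eqref{E:W1} gives $L\lesssim\tau^\beta$. Hence $z(s)$ converges at the stated rate.

Finally fix $R,\eps'>0$ with $\eps'<M_c/4$, and take times $t_n\to T$ with $U(t_n)\to\infty$. By \eqref{E:SPREAD}, for large $n$ some ball of radius $R$ carries mass at least $M_c-\eps'$. It meets the ball above, so it lies in $B_{3R}(x_*)$. Letting $n\to\infty$ and then $R,\eps'\to0$ gives $m\ge M_c$.
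\end{proof}

From now on the self-similar coordinates are centred at $x_*$.

\begin{proposition}\label{P:STAT}
There is $R_0$ such that, for every $R>R_0$,
\begin{equation}\label{E:STAT}
\lim_{s\to\infty}\int_s^{s+1}\Big(\int_{B_R}\tr\Sigma+\int_{B_R\setminus B_{R_0}}\hr\Big)ds'=0 .
\end{equation}
Every sequence $s_n\to\infty$ has a subsequence along which $\hr(s_n+s)$ converges vaguely, for each $s\in[0,1]$, to a measure $\mu$ independent of $s$. This measure has mass $m$ and is supported in $\overline{B_{R_0}}$.
\end{proposition}

\begin{proof}
The displacement $\zeta(s)=\tau^{-\beta}(z(s)-x_*)$ is bounded for large $s$. Let $R_0=\sup|\zeta|+2A$. The weights $k,\omega$ in $\D$ are now evaluated at $|y-\zeta|/A$, and the relative momentum seen by $\D$ is $J-\beta\zeta\hr$. Hence
\begin{equation}\label{E:SHIFT}
\int_{B_R}\tr\Sigma\lesssim_R\D+|\zeta|^2,\qquad\int_{B_R}|J-\beta\zeta\hr|\lesssim_R\D^{1/2},\qquad\int_{B_R\setminus B_{R_0}}\hr\lesssim_R\D .
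\end{equation}
We must show that $\zeta\to0$ on average. Let $\chi_0=\chi(\cdot/R_0)$, and set $m_0(s)=\int\chi_0\hr\ge M/2$ and $Y(s)=\int\chi_0\,y\hr$. By \eqref{E:SSCONT} and \eqref{E:SHIFT},
\[
Y'=\beta m_0\zeta+O(\D+\D^{1/2}).
\]
Maximality in $z$ gives $\int k\,(y-\zeta)\hr=0$. Moreover $|\chi_0-k|\,|y-\zeta|\lesssim k\omega|y-\zeta|^2$. Indeed, on $B_{R_0}$ we have $\chi_0-k=\omega$ and $k\gtrsim1$, while outside $B_{R_0}$ we have $\omega\gtrsim1$ and $\chi_0\lesssim k$. By \eqref{E:DCONTROLS} it follows that $Y=m_0\zeta+O(\D)$. So $Y'-\beta Y=O(\D+\D^{1/2})$. Since $Y$ is bounded,
\[
|Y(s)|\lesssim\int_s^\infty e^{-\beta(s'-s)}(\D+\D^{1/2})\,ds'\to0 .
\]
Now $|\zeta|^2\lesssim|\zeta|\lesssim|Y|+\D$, and \eqref{E:STAT} follows from \eqref{E:SHIFT} and \eqref{E:LIMIT}.

By \eqref{E:STAT} and \eqref{E:SSPSD}, $J(s_n+\cdot)\to0$ in $L^1_\loc$. Equation \eqref{E:SSCONT} then shows that a vague limit of $\hr(s_n)$ is also the limit of $\hr(s_n+s)$. Its support is given by \eqref{E:STAT}. Taking $f=\chi((x-x_*)/(R\tau^\beta))$ in \eqref{E:W1} gives $|\mu(\R^d)-m|\le C/R$ for all $R>R_0$.
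\end{proof}

\begin{lemma}\label{L:KINETIC}
Assume \eqref{E:RATE}. Then $\hat K$ is bounded, and along any sequence as in Proposition~\ref{P:STAT},
\[
\liminf_{n\to\infty}\hat K(s_n)\ge\frac{\beta^2}2\int|y|^2\,d\mu .
\]
\end{lemma}

\begin{proof}
The bound on $\hat K$ follows from \eqref{E:KU}. For $X\in C_c^\infty$, equation \eqref{E:SSMOM} now shows that $\int X\cdot J$ is uniformly Lipschitz in $s$. By \eqref{E:STAT} it tends to zero. Therefore $\hj(s_n)\rightharpoonup-\beta y\mu$. We conclude by using $\hat K\ge\int X\cdot\hj-\frac12\int|X|^2\hr$ with $X=-\beta y\chi(y/R_0)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
(i) Let $R_E=(2C_\eps/|E|)^{1/a}$. By \eqref{E:SPREAD}, $\M_{R_E}>M_c-\eps$ at all times. Take any finite $T'\le T$ with $(T'/3)^\beta\ge R_E$. By \eqref{E:REGIME}, the flow is concentrated for $-\log T'\le s\le1-\log T'$. We test \eqref{E:MONO} with a bump function on this interval. As $0\le\Theta\le\psi_*M$ and $2\kappa=(a-2)\beta$, we obtain
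\[
|E|(T')^{a\beta}\lesssim1+\hbar^2(T')^{(a-2)\beta}.
\]
This gives the claimed bound for $T'$, and hence for $T$.

(ii) The assertions up to \eqref{E:CORE} are contained in Lemma~\ref{L:LIMIT} and Proposition~\ref{P:STAT}. The lower bound on $\hat U$ follows by H\"older's inequality. Assume \eqref{E:RATE}. The limits $\mu$ then have mass $m$ and are uniformly bounded in $L^\gamma$, so their second moments are bounded below. Lemma~\ref{L:KINETIC} gives the two-sided bound on $\hat K$.

Suppose that $m=M_c$. A ball of radius $R$ either lies in $B_{2R_0+2R}$ or misses $B_{2R_0}$. So \eqref{E:CORE} gives $\limsup_s\M_R[\hr]\le M_c$ for each $R$. By \eqref{E:LOCG}, \eqref{E:SSENERGY} and the boundedness of $\hat G$,
\[
\limsup_{s\to\infty}\hat K\le\limsup_{s\to\infty}(\hat G-\hat U)\lesssim\sigma+(\sigma R)^{-a}.
\]
Letting $R\to\infty$ and then $\sigma\to0$ contradicts the lower bound on $\hat K$. Hence $m>M_c$.

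(iii) We first observe that, for any flow that blows up,
\begin{equation}\label{E:GAP}
\Theta_\infty<\psi_*M_c\quad\Longrightarrow\quad\eqref{E:RATE}.
\end{equation}
Indeed, by \eqref{E:THETALOW} there are then $r,\eps'>0$ with $\M_{rA\tau^\beta}\le M_c-\eps'$ near $T$, and \eqref{E:SPREAD} applies.

Since $E<0$, we have $M>M_c$. If $\hbar=1$ and $C_*\ge2M_c$, then \eqref{E:CRIT} forces $|E|\ge1$. For either value of $\hbar$, part (i) therefore gives $T^\beta\le2C_0|E|^{-1/a}$. We apply \eqref{E:LIMIT} at the initial time and use \eqref{E:PARABOLA}:
\[
\Theta_\infty\le\psi_*M-c\inf_z\int\min\{|E|^{2/a}|x-z|^2,1\}\rho(0)+C\hbar^2|E|^{-\frac{a-2}a}.
\]
If $C_*$ is large, the right side is less than $\psi_*M_c$. The choice of $C_*$ does not depend on $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:MAIN}]
Both sides of \eqref{E:CRIT} are continuous on $\{E<0\}\subset H^1$, so $\mathcal O$ is open. The behaviour of the solutions follows from Theorem~\ref{T:MAIN}.

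Let $M=M_c+\nu$ with $0<\nu<\eta$. By the optimality of \eqref{E:HLS}, scaling and density, there is a real $\varphi\in C_c^\infty$ with
\[
\int\varphi^2=M,\qquad U[\varphi^2]=1,\qquad G[\varphi^2]\ge1+2c\nu,
\]
where $c=c(d,a)>0$. Let $u_0=\lambda^{-d/2}\varphi(\cdot/\lambda)$. Its kinetic energy is $O(\lambda^{-2})$, so $E\le-c\nu\lambda^{-a}$ for small $\lambda$. The normalisation of $\varphi$ and H\"older's inequality bound $\int\min\{|x-z|^2,1\}\varphi^2$ from below by a constant depending only on $d$ and $a$. The left side of \eqref{E:CRIT} is thus at least $c'\nu^{2/a}$, while the right side tends to $C_*\nu$ as $\lambda\to0$. Since $2/a<1$, we get $u_0\in\mathcal O$ for small $\eta$ and $\lambda$.
\end{proof}

\section{Universality of the profile for the Newtonian kernel}\label{S:NEWTON}

\subsection{Formulation and statement of the result}

\subsubsection{Profiles and the main theorem}

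In this section $d\ge5$ and $a=d-2$. Thus $-\Delta W=c_d\delta_0$ with $c_d>0$, and
\[
\beta=\frac2d,\qquad\gamma=2-\frac2d,\qquad\alpha:=\frac1\theta=\frac d{d-2},\qquad q:=\gamma+\frac1d=2-\frac1d .
\]
We use the following theorem of Blanchet, Carrillo and Lauren\c cot \cite[Section 3]{BCL}. The densities of mass $M_c$ with $G=U<\infty$ are exactly the translates and mass-preserving dilates of one radial, nonincreasing, compactly supported function $Q$, the Lane-Emden star. We normalise it by $Q(0)=1$. It satisfies
\[
Q=(w_0)_+^\alpha,\qquad w_0=W*Q-c_0,\qquad c_0>0 .
\]
By Newton's theorem $w_0'(r)<0$ for all $r>0$.

A \emph{profile} is a nonzero, nonnegative, compactly supported $\mu\in L^q$ which solves \eqref{E:PROFILE} in distributions. Proposition~\ref{P:UNIQUE} below shows that for each $m\in(M_c,M_c+\eta)$ there is exactly one profile $Q_m$ of mass $m$. We write $\I(m)=\int|y|^2Q_m$.

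\begin{theorem}[Convergence to the homologous star]\label{T:PROFILE}
Let $d\ge5$ and $a=d-2$, and let $\eta$ be small. Suppose that an admissible flow with $M<M_c+\eta$ blows up at the homologous rate, and let $m,x_*$ be as in Theorem~\ref{T:MAIN}. Then, as $t\to T$,
\begin{gather*}
(T-t)^2\rho\big(t,x_*+(T-t)^{2/d}\,\cdot\,\big)\to Q_m\quad\text{in }L^\gamma(\R^d),\\
(T-t)^{2-4/d}K(t)\to\frac2{d^2}\I(m),\qquad\qquad\int_{B_R}\tr\Sigma\to0\quad\text{for every }R .
\end{gather*}
\end{theorem}

The last limit says that the velocity in the core becomes homologous.

\begin{corollary}\label{C:PROFILE}
Let $(d,a)=(5,3)$. Let $\mathcal S\supset\mathcal O$ be the set of $u_0\in H^1(\R^5)$ with $M<M_c+\eta$ whose solution blows up at the homologous rate. Then $\mathcal S$ is open, and $T$ and $m$ are continuous on $\mathcal S$. Each of these solutions satisfies
\[
\lim_{t\to T}(T-t)^{3/5}\|\nabla u(t)\|_{L^2}=\tfrac25\sqrt{\I(m)} .
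\]
There is $\eta'>0$ such that every $m\in(M_c,M_c+\eta')$ occurs.
\end{corollary}

\subsubsection{Proof strategy}

Proposition~\ref{P:STAT} provides only weak limits, and the dissipation does not see the pressure. Concentration or oscillation of $\hr$ could leave an extra pressure in the limit equation. We exclude concentration by a space-time $L^q$ bound (Lemma~\ref{L:PRESSURE}) and oscillation by compensated compactness (Lemma~\ref{L:CC}). Every limit is then a profile. We begin by classifying profiles, assuming neither symmetry nor connected support.

\subsection{Classification of profiles}

\begin{lemma}\label{L:CONNECTED}
Every profile $\mu$ is continuous, has mass greater than $M_c$, and satisfies
\begin{equation}\label{E:VIRIAL}
\int y\mu=0,\qquad G[\mu]-U[\mu]=\frac\delta a\int|y|^2\mu=\frac{\beta^2}2\int|y|^2\mu .
\end{equation}
If its mass is less than $1.1M_c$, then $\{\mu>0\}$ is connected.
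\end{lemma}

\begin{proof}
Testing \eqref{E:PROFILE} with constant vectors and with $y$ gives \eqref{E:VIRIAL}. The bound on the mass then follows from \eqref{E:HLS}.

Suppose that $\mu\in L^r$ with $q\le r<d$. Then $\nabla p(\mu)\in L^{r_1}$ with $1/r_1=2/r-1/d<1$. By the Sobolev inequality $\mu\in L^{r_2}$, where
\[
1-\frac1{r_2}=\frac2\gamma\Big(1-\frac1r\Big).
\]
Since $\gamma<2$, finitely many steps give $\mu\in L^r$ for some $r>d$. Then $\mu$ is bounded and $p(\mu)$ is Lipschitz.

Let $\Omega$ be a component of $\{\mu>0\}$ and let $\mu_\Omega=\mu\mathbf 1_\Omega$. On $\Omega$ we have $\mu^\theta=W*\mu+\frac\delta2|y|^2+\text{const}$. So $\mu^\theta-W*\mu_\Omega$ is subharmonic in $\Omega$ and negative on $\partial\Omega$, hence negative in $\Omega$. Multiplying by $\mu_\Omega$ and integrating gives $\gamma U[\mu_\Omega]\le2G[\mu_\Omega]$. By \eqref{E:HLS},
\[
\int\mu_\Omega\ge(1-1/d)^{d/2}M_c\ge(4/5)^{5/2}M_c>0.57M_c .
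\]
There is no room for two components.
\end{proof}

Fix a ball $B$ centred at the origin that contains the support of $Q$ in its interior. For bounded, compactly supported $f$ define
\[
\N f(y)=W*f(y)-W*f(0)-y\cdot\nabla W*f(0).
\]
Functions on $\bar B$ are extended by zero, and $\N$ is compact on $C(\bar B)$. The next lemma uses spherical harmonics and a Sturm comparison with the translation mode, as in the linear analyses of Jang and Makino \cite{JM} and of \cite{HJL}.

\begin{lemma}[Nondegeneracy]\label{L:NONDEG}
Let $V=\alpha(w_0)_+^{\alpha-1}$. The operator $\phi\mapsto\phi-\N(V\phi)$ is invertible on $C(\bar B)$.
\end{lemma}

\begin{proof}
It suffices to prove injectivity. Let $\phi=\N(V\phi)$, and extend $\phi$ to $\R^d$ by this formula. Then $-\Delta\phi=c_dV\phi$, $\phi(0)=0$ and $\nabla\phi(0)=0$. The component $f(r)$ of $\phi$ along a spherical harmonic of degree $l$ solves
\begin{equation}\label{E:ODE}
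f''+\frac{d-1}rf'-\frac{l(l+d-2)}{r^2}f+c_dVf=0 .
\end{equation}
Being bounded near the origin, $f$ is a multiple of the solution asymptotic to $r^l$. For $l=0,1$ the conditions at the origin force $f=0$.

Let $l\ge2$ and suppose that $f>0$ near $0$. The affine part of $\N$ does not contribute, so $f$ is a multiple of $r^{2-d-l}$ for large $r$. The function $v=-w_0'$ is positive on $(0,\infty)$, solves \eqref{E:ODE} with $l=1$, and is a multiple of $r^{1-d}$ for large $r$. We have
\[
\big(r^{d-1}(f'v-fv')\big)'=(l-1)(l+d-1)r^{d-3}fv .
\]
So the Wronskian starts from zero and is strictly increasing up to the first zero $r_1\le\infty$ of $f$. But it is nonpositive at $r_1$ if $r_1<\infty$, and it tends to zero if $r_1=\infty$. This is a contradiction.
\end{proof}

\begin{proposition}[Uniqueness of profiles]\label{P:UNIQUE}
For small $\eta$ and each $m\in(M_c,M_c+\eta)$ there is exactly one profile $Q_m$ of mass $m$, and it is radial. The function $\I$ is $C^1$. As $m\downarrow M_c$, the support of $Q_m$ shrinks to the origin and $\I'(m)\to+\infty$.
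\end{proposition}

\begin{proof}
\emph{Step 1: a branch of profiles.} Since $\alpha>1$, the map $w\mapsto w_+^\alpha$ is $C^1$ on $C(\bar B)$. By Lemma~\ref{L:NONDEG} and the implicit function theorem, for small $|b|$ the equation
\begin{equation}\label{E:FIXED}
w=1+\frac b2|y|^2+\N(w_+^\alpha)\qquad\text{on }\bar B
\end{equation}
has a unique solution $w_b$ near $w_0$. It is $C^1$ in $b$, and it is radial by uniqueness. The function $\mu_b=(w_b)_+^\alpha$ is supported inside $B$ and solves \eqref{E:PROFILE} with $b$ in place of $\delta$. Let $m(b)$ be its mass. As in \eqref{E:VIRIAL},
\[
G[\mu_b]-U[\mu_b]=\frac ba\int|y|^2\mu_b .
\]
We differentiate at $b=0$ and use $W*Q-Q^\theta=c_0$ on the support of $Q$. This gives $c_0m'(0)=a^{-1}\int|y|^2Q>0$. For $b>0$ and $\lambda=(b/\delta)^{1/d}$, the function $\lambda^{-d}\mu_b(\cdot/\lambda)$ is a profile of mass $m(b)$ with second moment $(b/\delta)^{2/d}\int|y|^2\mu_b$. This proves everything except uniqueness.

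\emph{Step 2: there are no other profiles.} It is enough to show that any sequence of profiles with masses $m_n\to M_c$ eventually lies on this branch. Translate and dilate the $n$-th profile, preserving its mass, to a function $f_n$ with $\max f_n=f_n(0)=1$. On the connected set $\Omega_n=\{f_n>0\}$,
\[
f_n^\theta=W*f_n+\frac{b_n}2|y-y_n|^2+\text{const}
\]
for some $b_n>0$ and $y_n\in\R^d$. By \eqref{E:VIRIAL} and \eqref{E:HLS}, $b_n\int|y-y_n|^2f_n\lesssim m_n-M_c$. Since $f_n\le1$, the integral is bounded below, and so $b_n\to0$. The maximum at the origin determines the affine part of the right side:
\[
f_n^\theta=\tilde w_n\mathbf 1_{\Omega_n},\qquad\tilde w_n:=1+\frac{b_n}2|y|^2+\N f_n .
\]
As $\tilde w_n$ vanishes on $\partial\Omega_n$, the functions $f_n^\theta$ are locally Lipschitz, uniformly in $n$. In particular a fixed amount of mass lies in $B_1$, and $U[f_n]\gtrsim1$.

Since $G[f_n]\ge U[f_n]$, inequality \eqref{E:LOCG} shows that for each small $\eps'>0$ there is $R$ with $\M_R[f_n]>M_c-\eps'$ for all $n$. For large $n$, a ball carrying this much mass must meet $B_1$. So the sequence is tight. A subsequence converges in every $L^r$, $1\le r<\infty$, and locally uniformly. The limit has mass $M_c$, satisfies $G=U$, and has its maximum $1$ at the origin. It is therefore $Q$, and $\tilde w_n\to w_0$ in $C^1(\bar B)$.

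Because $w_0'<0$, for large $n$ the set $\{\tilde w_n>0\}\cap B$ is connected and compactly contained in $B$. It thus equals $\Omega_n$. Consequently $\tilde w_n$ solves \eqref{E:FIXED}, and $f_n=\mu_{b_n}$. The dilation is determined by $b_n$, and the translation by the first identity in \eqref{E:VIRIAL}.
\end{proof}

\subsection{Pressure estimates}

For $\hbar=0$ and no attraction, the following bound is Serre's compensated integrability estimate \cite{Serre}. Like his proof, ours uses a Monge-Amp\`ere equation. We solve it at each fixed time, and the term with $\hbar$ then has a favourable sign.

\begin{lemma}\label{L:PRESSURE}
Let $(\rho,j,\Pi)$ satisfy \eqref{E:CONT}--\eqref{E:MOM} and \eqref{E:PSD}, with any $\hbar\ge0$, on a time interval of length at most one. Assume that $M\le2M_c$, $K+U\le L$ and $\rho\in L^q_{t,x}$. Then
\[
\iint\big(\rho^q+|\rho\nabla W*\rho|\big)\,dx\,dt\le C(d,L).
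\]
\end{lemma}

\begin{proof}
Let $f=\rho\nabla W*\rho$. Sum $\rho,j,\Pi,p(\rho)$ and $f$ over all translations by $\mathbb Z^d$. Then convolve them with the heat kernel of the torus $\mathbb T^d$ and with a mollifier in time. We denote the resulting smooth fields by $\rho,j,\Pi,p,f$; now $\rho>0$. The equations are linear in these fields, so they persist. So does \eqref{E:PSD}, because it says that the block matrix
\[
\begin{pmatrix}\rho&0&j^T\\0&\rho&\frac\hbar2\nabla\rho^T\\ j&\frac\hbar2\nabla\rho&\Pi\end{pmatrix}
\]
is nonnegative. Hence $\partial_tj+\dv S=f$, where
\begin{equation}\label{E:STRESS}
S=\Pi+p\,\Id-\frac{\hbar^2}4\nabla^2\rho\ge\frac{j\otimes j}\rho+p\,\Id-\frac{\hbar^2}4\rho\nabla^2\log\rho .
\end{equation}

For every smooth positive $F$ of mean one on $\mathbb T^d$ there is a unique smooth $\phi$ of mean zero with $H:=\Id+\nabla^2\phi>0$ and $\det H=F$, see \cite{Li,CL}. We take $F=\rho(t)/M$. By the implicit function theorem $\phi$ is smooth in $t$. Periodicity and $H>0$ imply $|\nabla\phi|\le\sqrt d$. The matrix $\rho H^{-1}$ is a constant multiple of the cofactor matrix of $H$, so it is divergence-free.

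Differentiating $\det H=\rho/M$ in time gives $-\dv j=\dv(\rho H^{-1}\nabla\phi_t)$. We multiply by $\phi_t$ and find
\begin{equation}\label{E:TIME}
\int j\cdot\nabla\phi_t=2\int j\cdot\nabla\phi_t+\int\rho H^{-1}\nabla\phi_t\cdot\nabla\phi_t\ge-\int\frac{Hj\cdot j}\rho .
\end{equation}
Differentiating twice in space gives, with summation over repeated indices,
\[
\partial_{kl}\log\rho=(H^{-1})_{in}\partial_{in}H_{kl}-\tr(H^{-1}\partial_kH\,H^{-1}\partial_lH).
\]
The traces form a Gram matrix in $(k,l)$. Multiplying by $\rho H_{kl}$ and integrating by parts, we get
\begin{equation}\label{E:QUANTUM}
\int\rho H:\nabla^2\log\rho\le-\int\rho(H^{-1})_{in}\partial_iH_{kl}\partial_nH_{kl}\le0 .
\end{equation}
From \eqref{E:STRESS}--\eqref{E:QUANTUM} and $\tr H\ge d(\det H)^{1/d}$ we obtain
\begin{align*}
\frac d{dt}\int j\cdot\nabla\phi&=\int S:(H-\Id)+\int f\cdot\nabla\phi+\int j\cdot\nabla\phi_t\\
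&\ge dM^{-1/d}\int p\rho^{1/d}-CL-C\int|f| .
\end{align*}
Also $|\int j\cdot\nabla\phi|\lesssim\sqrt L$. We integrate in time and remove the mollification by Fatou's lemma. For the periodised fields, $p\rho^{1/d}$ dominates the periodisation of $p(\rho)\rho^{1/d}$. Returning to the original fields on $\R^d$, we have shown that
\[
\iint\rho^q\le C(L)+C\iint|f| .
\]

Finally, \eqref{E:LOC} with $\nu=d-1$ gives $\int|f|\le C\M_R^{1/d}\int\rho^q+CR^{1-d}$. Since $U\le L$, H\"older's inequality makes $\M_R$ uniformly small for small $R$. As $\iint\rho^q$ is finite, we can absorb it on the left.
\end{proof}

\subsection{Convergence and proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{T:PROFILE}]
\emph{Step 1: every limit is a profile.} Take $s_n$ and $\mu$ as in Proposition~\ref{P:STAT}. Let $\tau_n=e^{-s_n}$, and let $\hr_n,J_n,\Sigma_n$ be the fields at time $s_n+s$, $0<s<1$. The function
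\[
\tau_n^{\beta d}\rho(T+\tau_nt,x_*+\tau_n^\beta x),\qquad-1\le t\le-1/e,
\]
with the corresponding momentum and stress, solves \eqref{E:CONT}--\eqref{E:MOM} with $\hbar$ replaced by $\hbar_n=\hbar\tau_n^\kappa$. Its energies are bounded by \eqref{E:RATE}. Lemma~\ref{L:PRESSURE} therefore bounds $\hr_n$ in $L^q$ and $\hr_n\nabla W*\hr_n$ in $L^1$ on $(0,1)\times\R^d$. In particular $\mu\in L^q$. By \eqref{E:STAT} and \eqref{E:SSPSD},
\begin{equation}\label{E:SMALL}
J_n,\ \Sigma_n,\ \hbar_n\nabla\hr_n\to0\qquad\text{in }L^1_\loc .
\end{equation}

Let a tilde denote spatial mollification at scale $\hbar_n$; if $\hbar=0$ it has no effect. Write $\varrho_n$ for the mollification of $\hr_n$. By \eqref{E:SMALL}, both $\varrho_n-\hr_n$ and $\hbar_n^2\Delta\varrho_n$ tend to zero in $L^1_\loc$. By interpolation with $L^q$, the first also tends to zero in $L^\gamma_\loc$. The difference $\widetilde{p(\hr_n)}-p(\varrho_n)$ therefore tends to zero in distributions. It is nonnegative by Jensen's inequality, so it tends to zero in $L^1_\loc$. Mollifying \eqref{E:SSCONT}--\eqref{E:SSMOM} gives $\partial_s\varrho_n=-\dv\tilde J_n$ and
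\[
\nabla p(\varrho_n)=-\partial_s\tilde J_n-\dv\tilde\Sigma_n+\nabla\Big(p(\varrho_n)-\widetilde{p(\hr_n)}+\frac{\hbar_n^2e^{-2\kappa s}}4\Delta\varrho_n\Big)+g_n,
\]
with $g_n$ bounded in $L^1_\loc$. Lemma~\ref{L:CC} shows that $\varrho_n$, and hence $\hr_n$, converges to $\mu$ in $L^\gamma_\loc$.

We can now pass to the limit in \eqref{E:SSMOM}. For a compactly supported test field $X$, the mass outside $B_R$ contributes $O(R^{-a-1})$ to $\B_{\hr_n}[X]$. The rest converges by the Hardy-Littlewood-Sobolev inequality. Thus $\mu$ is a profile of mass $m$, so $\mu=Q_m$. Since the sequence was arbitrary, $\hr(s)\to Q_m$ vaguely as $s\to\infty$.

\emph{Step 2: convergence of the energies.} For large $R$ split $\hr=\rho_1+\rho_2+\rho_3$ according to the regions $B_{2R_0}$, $B_R\setminus B_{2R_0}$ and $\R^d\setminus B_R$. Then $\rho_1\rightharpoonup Q_m$ in $L^\gamma$. By \eqref{E:LOC} the contribution to $G[\rho_1]$ near the diagonal is uniformly small, so $G[\rho_1]\to G[Q_m]$. The mass of $\rho_2$ tends to zero, so all terms of $\hat G$ involving $\rho_2$ tend to zero. The interaction of $\rho_1$ with $\rho_3$ is $O(R^{-a})$. Finally $G[\rho_3]\le\frac12U[\rho_3]$ for small $\eta$ and large $s$, by \eqref{E:HLS}. We insert these facts in \eqref{E:SSENERGY} and let $R\to\infty$. With \eqref{E:VIRIAL} this gives
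\[
\limsup_{s\to\infty}\Big(\hat K+U[\rho_1]+\frac12U[\hr-\rho_1]\Big)\le G[Q_m]=\frac{\beta^2}2\I(m)+U[Q_m].
\]
On the other hand $\liminf\hat K\ge\frac{\beta^2}2\I(m)$ by Lemma~\ref{L:KINETIC}, and $\liminf U[\rho_1]\ge U[Q_m]$. So both quantities converge to these lower bounds, and $U[\hr-\rho_1]\to0$. Uniform convexity gives $\hr\to Q_m$ in $L^\gamma(\R^d)$. For $R>R_0$, the weak limit $\hj\rightharpoonup-\beta yQ_m$ yields
\[
\int\chi(y/R)\tr\Sigma\le2\hat K+\int\chi(y/R)\big(2\beta y\cdot\hj+\beta^2|y|^2\hr\big)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:PROFILE}]
The limit of the gradient norm is part of Theorem~\ref{T:PROFILE}.

\emph{Step 1: the value of $\Theta_\infty$.} For $u_0\in\mathcal S$ the rescaled maximisers $\zeta(s)$ stay bounded and $\hr\to Q_m$ vaguely. Hence $\Theta_\infty=\Theta[Q_m;1]$. For small $\eta$ the profile $Q_m$ is supported in $B_{A/8}$. By \eqref{E:PARABOLA} the maximum is then attained at $z=0$, $h=0$, and
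\[
\Theta_\infty=\vartheta(m):=\psi_*m-\frac{\I(m)}{2A^2}.
\]
By Proposition~\ref{P:UNIQUE}, for small $\eta$ the function $\vartheta$ is continuous and strictly decreasing, and $\vartheta<\psi_*M_c$.

\emph{Step 2: continuity of $T$.} Let $u_0^n\to u_0\in\mathcal S$ in $H^1$, with lifespans $T_n$. We know that $\liminf T_n\ge T$. Let $T'=T+\sigma$ with $\sigma>0$ small, and suppose that $T_n\ge T'$ for arbitrarily large $n$. Put $\Lambda=\psi_*(m-M_c)/2>0$ and $t_1=T-L\sigma$. Since $\Theta$ is Lipschitz in $\log\tau$, we can fix $L$ so large that for all small $\sigma$
\[
\Theta[\rho(t_1);T'-t_1]<\psi_*M_c .
\]
Because of the atom of $\rho_T$, there is $t_2\in(t_1,T)$ with
\[
\Theta[\rho(t_2);T'-t_2]>\psi_*M_c+\Lambda .
\]
Both inequalities hold for $u^n$ when $n$ is large. For small $\sigma$ its correction term also satisfies $e(\tau)\le\Lambda/3$ on $[t_1,T')$.

Consider $\Theta$ for $u^n$ and the time $T'$. Let $t_3$ be the last time in $[t_1,t_2]$ at which $\Theta=\psi_*M_c$. By \eqref{E:REGIME} the flow is concentrated on $[t_3,t_2]$, and $\tilde\Theta$ is larger at $t_2$ than at $t_3$. So $\tilde\Theta'>0$ somewhere in between. By \eqref{E:MONO2}, $\tilde\Theta$ then increases exponentially in $s$ for as long as the flow stays concentrated. During that time, after $t_2$, we have $\Theta\ge\psi_*M_c+2\Lambda/3$. The flow therefore stays concentrated up to $T'$, which contradicts the boundedness of $\tilde\Theta$. We conclude that $T_n\to T$.

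\emph{Step 3: openness and continuity of $m$.} Apply \eqref{E:LIMIT} to $u^n$ at a fixed time $t$ near $T$. Letting $n\to\infty$ and then $t\to T$ gives
\[
\limsup_{n\to\infty}\Theta^n_\infty\le\vartheta(m)<\psi_*M_c .
\]
By \eqref{E:GAP}, $u_0^n\in\mathcal S$ for large $n$, so $\mathcal S$ is open. Since $\Theta^n_\infty=\vartheta(m_n)$, we also get $\liminf m_n\ge m$.

For the opposite bound, \eqref{E:W1} gives $m_n\le\M_{2r}[|u^n(t)|^2]+C(T_n-t)^\beta/r$ for $r>0$ and $t$ near $T$. We let $n\to\infty$, then $t\to T$, and then $r\to0$. The largest atom of $\rho_T$ has mass $m$, so $\limsup m_n\le m$.

\emph{Step 4: the range of $m$.} We have $\sqrt Q=(w_0)_+^{5/6}\in H^1$. For small $\nu>0$ consider
\[
u_0^\nu=(1+\nu)^{1/2}\nu^{-5}\sqrt{Q}(\cdot/\nu^2).
\]
Its mass is $(1+\nu)M_c$, its kinetic energy is $O(\nu^{-4})$, and $G-U\approx\nu^{-5}$. The left side of \eqref{E:CRIT} is comparable to $\nu^{2/3}$ and the right side is $O(\nu)$. So $\nu\mapsto u_0^\nu$ is a continuous path in $\mathcal O$ for $0<\nu\le\nu_0$. Along it $m$ is continuous and $M_c<m\le(1+\nu)M_c$. The intermediate value theorem completes the proof.
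\end{proof}

\appendix
\section{Appendix}\label{S:APP}

\subsection{A compactness lemma}

The following statement is of div-curl type \cite{Tartar}. The usual div-curl lemma would require control of $\rho^{\gamma+1}$, which we do not have. We write $\Dv$ and $D$ for the divergence and gradient in $(t,x)$, and $\nabla$ for the gradient in $x$.

\begin{lemma}\label{L:CC}
Let $q>\gamma>1$, let $\Omega\subset\R^{1+d}$ be open, and let $0\le\rho_n\rightharpoonup\rho$ in $L^q(\Omega)$. Suppose that
\[
\partial_t\rho_n=\Dv F_n+f_n,\qquad\nabla\rho_n^\gamma=\Dv H_n+g_n,
\]
where $F_n,H_n\to0$ in $L^1_\loc$ and $f_n,g_n$ are bounded in $L^1_\loc$. Then $\rho_n\to\rho$ in $L^\gamma_\loc$.
\end{lemma}

\begin{proof}
Multiplying $\rho_n$ by a nonnegative cutoff preserves the hypotheses. So we may assume that all functions live on $\R^{1+d}$ and have a common compact support. Along a subsequence $P_n:=\rho_n^\gamma\rightharpoonup P$ in $L^{q/\gamma}$.

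Fix $\eps\in(0,1)$. The difference between $f_n$ and its mollification at scale $r$ is the divergence of a field with $L^1$ norm $O(r)$, and likewise for $g_n$. Moving these fields into $F_n$ and $H_n$, we may assume for large $n$ that
\[
\|F_n\|_{L^1}+\|H_n\|_{L^1}\le\eps,\qquad\|f_n\|_{L^2}+\|g_n\|_{L^2}\le C_\eps .
\]
Let $Z_n=P_n+|F_n|+|H_n|$. Then $\nabla Z_n=\Dv H_n'+g_n$, where $|H_n'|\lesssim Z_n$ and $\|H_n'\|_{L^1}\lesssim\eps$.

Let $w^\sigma$ denote the heat flow of $w$ in $\R^{1+d}$ at time $\sigma$. Differentiating $\int(\sqrt{1+(w^\sigma)^2}-1)$ in $\sigma$ shows that
\begin{equation}\label{E:HEAT}
\int_0^\infty\!\!\int_{|w^\sigma|\le L}|Dw^\sigma|^2\le(1+L^2)^{3/2}\|w\|_{L^1}.
\end{equation}
On the set $\{Z_n^\sigma\le L\}$ the functions $F_n^\sigma$ and $(H_n')^\sigma$ are bounded in terms of $L$. So is $\rho_n^\sigma$, by Jensen's inequality. The equations and \eqref{E:HEAT} therefore give
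\begin{align*}
\int_0^{\sigma_0}\!\!\int_{Z_n^\sigma\le L}\big(|D\rho_n^\sigma|^2+|DZ_n^\sigma|^2\big)&\lesssim_L1,\\
\int_0^{\sigma_0}\!\!\int_{Z_n^\sigma\le L}\big(|\partial_t\rho_n^\sigma|^2+|\nabla Z_n^\sigma|^2\big)&\lesssim_L\eps+\sigma_0C_\eps^2 .
\end{align*}

Let $b:[0,\infty)\to[0,\infty)$ be smooth, concave and nondecreasing, and constant on $[L,\infty)$. Then
\[
\frac d{d\sigma}\int\rho_n^\sigma b(Z_n^\sigma)=-\int\rho_n^\sigma b''(Z_n^\sigma)|DZ_n^\sigma|^2-2\int b'(Z_n^\sigma)\big(\partial_t\rho_n^\sigma\,\partial_tZ_n^\sigma+\nabla\rho_n^\sigma\cdot\nabla Z_n^\sigma\big).
\]
The first term on the right is nonnegative, and each product in the second has one small factor. By the Cauchy-Schwarz inequality,
\[
\int\rho_nb(P_n)\le\int\rho_nb(Z_n)\le\int\rho_n^{\sigma_0}b(Z_n^{\sigma_0})+C_b(\eps+\sigma_0C_\eps^2)^{1/2}.
\]
Replacing $Z_n^{\sigma_0}$ by $P_n^{\sigma_0}$ on the right costs at most $C_b\eps$. Indeed, the integrand changes only where $P_n^{\sigma_0}\le L$, and there $\rho_n^{\sigma_0}\le L^{1/\gamma}$. We let $n\to\infty$, then $\sigma_0\to0$, and then $\eps\to0$, and obtain
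\[
\limsup_{n\to\infty}\int\rho_nb(P_n)\le\int\rho\,b(P).
\]
Now let $b(r)$ tend to $r^{1-1/\gamma}$ from below, locally uniformly. Since the functions $P_n$ are uniformly integrable,
\[
\int P\le\int\rho P^{1-1/\gamma}\le\|\rho\|_{L^\gamma}\Big(\int P\Big)^{1-1/\gamma}.
\]
Thus $\lim\|\rho_n\|_{L^\gamma}\le\|\rho\|_{L^\gamma}$, and the convergence is strong.
\end{proof}

\end{document}
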